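# The figure in the carpet: homology of the homeomorphism groups of Sierpiński spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The homeomorphism groups of the universal dendrite and of the universal curve are acyclic. We determine the homology of the homeomorphism group of the universal *planar* curve, the Sierpiński carpet: it is the homology of $B\mathrm O(3)$.

More generally, the homeomorphism group of the Sierpiński space carved out of a closed smooth manifold has the same homology and the same bounded cohomology as the homeomorphism group of the manifold. This persists under any prescription of the local action on the peripheral spheres.

The proofs rest on an extension of Thurston's theorem to dense groups of homeomorphisms that need not contain any isotopy.

## 1. Introduction

> *It was something, I guessed, in the primal plan; something like a complex figure in a Persian carpet.*
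>
> — Henry James, *The Figure in the Carpet*

Consider the Sierpiński carpet $S$. Collapsing each peripheral circle to a point yields a $2$-sphere on which $\mathrm{Homeo}(S)$ acts faithfully. This group contains no non-constant path, because an isotopy cannot carry one peripheral circle to another. Nevertheless, its homology as an abstract group is that of the classifying space of the full orthogonal group of the sphere.

**Theorem 1.1.** *There is an isomorphism $\mathrm H_*(\mathrm{Homeo}(S),\mathbf Z)\cong \mathrm H_*(B\mathrm O(3),\mathbf Z)$. For the orientation-preserving subgroup,*
$$\mathrm H^*(\mathrm{Homeo}^+(S),\mathbf Z)\cong \mathbf Z[W_3,p_1]/(2W_3),\qquad \deg W_3=3,\quad \deg p_1=4.$$
*In particular, $\mathrm{Homeo}^+(S)$ has Schur multiplier $\mathbf Z/2$ and non-zero rational homology in every degree divisible by four.*

The other classical universal curves behave differently. Sergiescu and Tsuboi [ST] proved that the homeomorphism groups of the Menger compacta are **acyclic**, that is, have no integral homology in positive degrees. Duchesne, Monod and Wesolek [DMW] proved the same for the universal Ważewski dendrite. To our knowledge, the higher homology of the carpet group had not been computed.

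Let now $M$ be a closed connected smooth manifold of dimension $n\ge2$. Replacing each point of a countable dense set by an $(n-1)$-sphere produces the **Sierpiński space** $S_M$ and an embedding $\mathrm{Homeo}(S_M)\to\mathrm{Homeo}(M)$. A superscript $\tau$ will indicate the compact-open topology; without it, groups are discrete. A map is called **acyclic** if its homotopy fibre has the integral homology of a point. Such a map induces isomorphisms in homology and cohomology.

**Theorem 1.2.** *The map $B\mathrm{Homeo}(S_M)\to B\mathrm{Homeo}(M)^\tau$ is acyclic.*

**Corollary 1.3.** *Let $M$ be an orientable surface of genus at least two. Then $\mathrm{Homeo}(S_M)$ maps onto the extended mapping class group of $M$ with acyclic kernel. Hence these two groups have the same homology.*

The corresponding statement holds for bounded cohomology, always taken with real coefficients.

**Theorem 1.4.** *The restriction $\mathrm H_b^*(\mathrm{Homeo}(M))\to \mathrm H_b^*(\mathrm{Homeo}(S_M))$ is an isomorphism in all degrees.*

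This is a comparison rather than a full computation: we do not determine the bounded cohomology of $\mathrm{Homeo}(M)$. What is known about surfaces does, however, carry over to carpets.

**Corollary 1.5.** *The group $\mathrm{Homeo}^+(S)$ has vanishing $\mathrm H^2_b$ and $\mathrm H_b^3$, and no positive power of $p_1$ is a bounded class. The acyclic kernel in Corollary 1.3 has infinite-dimensional $\mathrm H^2_b$.*

<center>* * *</center>

The kaleidoscopic groups of [DMW] are obtained by prescribing how dendrite homeomorphisms act around branch points. Their homology depends on this prescription: the full homeomorphism group of the universal dendrite is acyclic, whereas the trivial local action gives a Schur multiplier of infinite rank.

The construction has a counterpart for Sierpiński spaces. Given $\Gamma\le\mathrm{Homeo}(\mathbf S^{n-1})$, we define a **kaleidoscopic group** $\mathscr K(\Gamma)\le \mathrm{Homeo}(S_M)$ by requiring that the maps induced between peripheral spheres belong to $\Gamma$. This time, the local action leaves no trace in homology.

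**Theorem 1.6.** *For every $\Gamma$, Theorems 1.2 and 1.4 hold with $\mathscr K(\Gamma)$ in place of $\mathrm{Homeo}(S_M)$. They also hold for the stabilizer in $\mathrm{Homeo}(M)$ of any countable dense subset.*

<center>* * *</center>

All these results are instances of one principle. Given $G\le \mathrm{Homeo}(M)$, call a map **admissible** on a set if it agrees with some element of $G$ near each point of that set. We say that $G$ is **flexible** if every homeomorphism $h$ of $M$ that is admissible on a closed set $C$ is a uniform limit of elements of $G$ equal to $h$ on $C$. For $U\subseteq M$ open, $G(U)$ denotes the subgroup of elements with compact support in $U$.

**Theorem 1.7.** *Let $G\le\mathrm{Homeo}(M)$ be flexible.*

1. *If $G(B)$ is acyclic for every open set $B\cong\mathbf R^n$, then $BG\to B\mathrm{Homeo}(M)^\tau$ is acyclic.*
2. *In any case, $\mathrm H^*_b(\mathrm{Homeo}(M))\to\mathrm H_b^*(G)$ is an isomorphism.*

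*Both statements remain true if $\mathrm{Homeo}(M)$ is replaced by an open subgroup and $G$ by its intersection with that subgroup.*

For $G=\mathrm{Homeo}(M)$, part (1) is Thurston's theorem [Th, McD]. The idea of cutting a $q$-dimensional family into pieces supported in $q$ small balls is also Thurston's; see Mather's account [Ma2] and Nariman's generalization [Na]. In those works a continuous family is reparametrized by a partition of unity. Our groups have no continuous families, so we construct a purely set-theoretic substitute, which interpolates between finitely many nearby group elements.

Part (2) has forerunners in the comparison of smooth and topological quasimorphisms by Bowden, Hensel and Webb [BHW], and in the results of Monod and Nariman [MN] on the circle and the disc. We deduce it from the bounded acyclicity of the group of sequences tending to the identity.

**Location of the proofs.** Section 3 constructs $S_M$ and $\mathscr K(\Gamma)$, and checks the hypotheses of Theorem 1.7. The interpolation is Theorem 4.4, and its homological use is Proposition 5.1. The two parts of Theorem 1.7 are proved in Sections 6 and 7, each of which ends with the corresponding applications.

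## 2. Preliminaries

### 2.1. General notation

Fix a Riemannian metric $d$ on $M$ and put $\mathscr H=\mathrm{Homeo}(M)$. For a map $f$ from a subset of $M$ to $M$, let $\|f\|=\sup_x d(f(x),x)$. We give $\mathscr H$ the left-invariant metric $\|g^{-1}h\|$, which induces the compact-open topology. A **ball** in $M$ is an open subset homeomorphic to $\mathbf R^n$.

For a group $L$, let $C_k(L)$ be the free abelian group on $L^{k+1}$, with the usual boundary. Its coinvariants under left translation form the bar complex $\bar C_*(L)$. For a subgroup $L'\le L$, we regard $\bar C_*(L')$ as a subcomplex of $\bar C_*(L)$.

Let $1\in T\subseteq L$. A family of elements of $L$ is **$T$-small** if $g^{-1}g'\in T$ for any two of its members. The $T$-small simplices span subcomplexes $C^T_*(L)$ and $\bar C^T_*(L)$. When $L\le\mathscr H$ and $T=\{g\in L:\|g\|<\delta\}$, we write $\delta$ in place of $T$.

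### 2.2. Background on manifolds

We use three classical facts.

**(M1)** The group $\mathscr H^\tau$ is locally contractible [EK, Corollary 1.1].

**(M2)** Let $A\subseteq V\subseteq M$ with $A$ compact and $V$ open. For each $\eta>0$ there is $\theta>0$ such that every embedding $f\colon V\to M$ with $\|f\|<\theta$ agrees on $A$ with some $h\in\mathscr H$ satisfying $\|h\|<\eta$. This is the standard consequence of [EK, Theorem 5.1].

**(M3)** Let $\psi,\psi'$ be germs at $0$ of embeddings of $\mathbf R^n$ into a ball $B$ that induce the same orientation of $B$. Then $u\psi=\psi'$ near $0$ for some $u\in\mathscr H(B)$. This follows from the annulus theorem [Ki, Qu]; for $n=2$ the Schoenflies theorem suffices.

### 2.3. Background on cohomology

A group $L$ is **binate** if for every finitely generated $L_0\le L$ there are a homomorphism $\psi\colon L_0\to L$ and $t\in L$ with $t^{-1}\psi(g)t=g\,\psi(g)$ for all $g\in L_0$. Binate groups are acyclic [Ber]; the argument goes back to Mather [Ma1].

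A group $L$ has **commuting conjugates** if for every finitely generated $L_0\le L$ there is $t\in L$ with $[L_0,t^mL_0t^{-m}]=1$ for all $m\ge1$. This property passes to quotients and to arbitrary direct products. It implies that $L$ is **boundedly acyclic**, meaning $\mathrm H_b^k(L)=0$ for all $k>0$ [CFLM, Theorem 1.3].

If a surjective homomorphism has boundedly acyclic kernel, then it induces an isomorphism in bounded cohomology; see [MR] and [MN, Section 2].

**Lemma 2.1.** *For each $k\ge1$ there is a constant $\lambda_k$ with the following property. In any group with commuting conjugates, every real $\ell^1$-cycle $z$ of degree $k$ bounds an $\ell^1$-chain of norm at most $\lambda_k\|z\|_1$.*

*Proof.* Bounded acyclicity implies the vanishing of $\ell^1$-homology in positive degrees [MM]. The open mapping theorem therefore gives a constant for each group. Suppose that the best constants were unbounded along a sequence of groups. The product of these groups has commuting conjugates and retracts onto each factor, so its constant would work for all of them. This is a contradiction. ∎

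## 3. Defining Sierpiński spaces and their groups

### 3.1. Framings

**Definition 3.1.** A **framing** is a countable dense set $Q\subseteq M$ together with embeddings $\varphi_v\colon\mathbf R^n\to M$, for $v\in Q$, such that $\varphi_v(0)=v$. It is **kaleidoscopic** if every oriented ball contains some $v\in Q$ for which $\varphi_v$ preserves the orientation near $0$.

Every countable dense set carries a kaleidoscopic framing. Indeed, run through a countable base of balls, choose in each of them two unused points, and give these points charts of opposite orientations. From now on, all framings are kaleidoscopic.

For $v\in Q$, let $M_v$ be the compact manifold obtained by replacing $v$ with a boundary sphere $\Sigma_v=\mathbf S^{n-1}$, using the polar coordinates of $\varphi_v$. We define
$$S_M=\Big\{(y_v)\in\prod_{v\in Q}M_v:\ \text{all } y_v \text{ have the same image in } M\Big\}.$$
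The fibre of $S_M\to M$ over $v\in Q$ is the **peripheral sphere** $\Sigma_v$. All other fibres are points.

Suppose that $h\in\mathscr H$ maps $v\in Q$ to $w\in Q$ and lifts to a homeomorphism $M_v\to M_w$. The restriction $\sigma(h,v)\in\mathrm{Homeo}(\mathbf S^{n-1})$ of this lift to the boundary is the **local action** of $h$ at $v$. Its existence and its value depend only on the germ of $h$ at $v$. Following the model of [DMW], we define
$$\mathscr K(\Gamma)=\{h\in\mathscr H:\ h(Q)=Q,\ \text{and } \sigma(h,v) \text{ exists and lies in }\Gamma\text{ for all }v\in Q\}.$$
This group acts faithfully on $S_M$.

### 3.2. Peripheral spheres

For $M=\mathbf S^n$, the description of the Sierpiński space as a blow-up appears in [TW] and [dS]. We prove what we need for general $M$.

**Proposition 3.2.** *We have $\mathrm{Homeo}(S_M)=\mathscr K(\mathrm{Homeo}(\mathbf S^{n-1}))$. If $M=\mathbf S^2$, then $S_M$ is the Sierpiński carpet.*

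*Proof.* Enumerate $Q$. Let $\widehat M_k$ be obtained from $M$ by blowing up the first $k$ points and capping each $\Sigma_v$ with a closed $n$-disc $D_v$. The map $\widehat M_{k+1}\to\widehat M_k$ collapses a collared disc, so it is a uniform limit of homeomorphisms. By Brown's theorem on inverse limits of such maps [Br], the inverse limit $\widehat M$ is homeomorphic to $M$.

The discs $D_v$ embed disjointly in $\widehat M$, and their diameters tend to zero. The union of their interiors is dense, because $Q$ is dense, and its complement is $S_M$. When $M=\mathbf S^2$, these properties characterize the carpet by Whyburn's theorem [Wh].

Call an embedded $(n-1)$-sphere $\Sigma\subseteq S_M$ *one-sided* if each of its points has arbitrarily small open neighborhoods $U$ in $S_M$ with $U\setminus\Sigma$ connected. We claim that the one-sided spheres are exactly the peripheral ones.

The projection $S_M\to M_v$ is a closed surjection with connected fibres, and it is injective over the boundary. The preimages of small half-balls in $M_v$ therefore show that $\Sigma_v$ is one-sided.

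Suppose that $\Sigma$ is not peripheral. By invariance of domain, it neither contains nor is contained in any $\Sigma_v$. A continuum admits no non-trivial countable partition into closed sets (Sierpiński's theorem), so some $y\in\Sigma$ lies in no $D_v$. By Jordan–Brouwer separation, $y$ has an open neighborhood $O$ in $\widehat M$ such that $O\setminus\Sigma$ is the disjoint union of two open sets $O_1,O_2$, both accumulating at $y$.

It suffices to show that each $O_i\cap S_M$ accumulates at $y$. If not, $O_i\cap S_M$ misses some neighborhood $O'\subseteq O$ of $y$. The points of $O_i$ near $y$ then lie in the interiors of discs $D_v$. Since the diameters tend to zero and $y$ lies in no disc, one such disc is contained in $O'$. Its interior is connected and misses $\Sigma$, so it lies in $O_i$. Its boundary lies in $S_M\cap O'\cap\overline{O_i}$, hence in $\Sigma$. This is impossible, and the claim follows.

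Thus every homeomorphism of $S_M$ permutes the peripheral spheres. It consequently descends to $M$ and to homeomorphisms $M_v\to M_w$, and it is determined by these maps. ∎

### 3.3. Back-and-forth

The next statement refines Bennett's argument for countable dense homogeneity [Ben].

**Proposition 3.3.** *Let $(Q,\varphi)$ and $(Q',\varphi')$ be framings, $h\in\mathscr H$, $U\subseteq M$ open and $\epsilon\colon U\to(0,\infty)$ continuous. There is $g\in\mathscr H$ such that:*

1. *$g=h$ outside $U$, and $d(g(x),h(x))\le\epsilon(x)$ for $x\in U$;*
2. *$g(Q\cap U)=Q'\cap h(U)$;*
3. *at each point of $Q\cap U$, the local action of $g$ from the first framing to the second exists and is trivial.*

*Proof.* We construct $h_j\in\mathscr H$ and increasing finite sets $F_j\subseteq Q\cap U$, starting from $h_0=h$ and $F_0=\varnothing$. We require that $h_j=h$ outside $U$, that $h_j(F_j)\subseteq Q'$, and that $h_j\varphi_v=\varphi'_{h_j(v)}$ near $0$ for $v\in F_j$. Fix enumerations of $Q$ and $Q'$.

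If $j$ is even, let $v$ be the first point of $(Q\cap U)\setminus F_j$. Choose a ball $B\ni h_j(v)$ with closure in $h(U)\setminus h_j(F_j)$. Then choose $w\in Q'\cap B$ such that $\varphi'_w$ and $h_j\varphi_v$ induce the same orientation of $B$.

If $j$ is odd, let $w$ be the first point of $(Q'\cap h(U))\setminus h_j(F_j)$. Choose such a ball $B\ni w$, and then a point $v\in Q\cap h_j^{-1}(B)$ satisfying the same orientation condition.

In both cases, (M3) gives $u\in\mathscr H(B)$ with $uh_j\varphi_v=\varphi'_w$ near $0$. Put $h_{j+1}=uh_j$ and $F_{j+1}=F_j\cup\{v\}$.

Fix a metric on each blow-up. We take $B$ so small that the following hold:

- $B$ has diameter less than $2^{-j}$ in $M$ and in the blow-up at each point of $h_j(F_j)$;
- $h_j^{-1}(B)$ has diameter less than $2^{-j}$ in $M$ and in the blow-up at each point of $F_j$;
- $\operatorname{diam}B\le 2^{-j-1}\epsilon(x)$ for all $x\in h_j^{-1}(B)$.

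Then $h_j$ and $h_j^{-1}$ converge uniformly to mutually inverse homeomorphisms $g$ and $g^{-1}$, which satisfy (1) and (2). For each $v\in Q\cap U$, the lifts of $h_j$ to $M_v$ are eventually defined and are the identity on the boundary sphere. They and their inverses also converge uniformly, which gives (3). ∎

Taking $U=M$ shows that $S_M$ and the conjugacy class of $\mathscr K(\Gamma)$ do not depend on the framing.

**Proposition 3.4.** *Let $G$ be $\mathscr K(\Gamma)$ or the stabilizer of $Q$. Then $G$ is flexible, and $G(B)$ is acyclic for every ball $B$.*

*Proof.* Membership of a homeomorphism $g$ in $G$ is a condition on its germs. The condition is void at any point $x$ with $x\notin Q$ and $g(x)\notin Q$.

Let $h$ be admissible on a closed set $C$. If $C$ is empty, apply Proposition 3.3 with $U=M$. Otherwise, choose $r>0$ such that $h$ is admissible on the closed $r$-neighborhood of $C$ and no point of $Q$ is at distance exactly $r$ from $C$. Apply Proposition 3.3 with $U$ the complement of that neighborhood. At a point $x$ at distance $r$, neither $x$ nor $g(x)=h(x)$ lies in $Q$. At points closer to $C$, the germ of $g$ is that of $h$. Hence $g\in G$, and $G$ is flexible.

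We now show that $G(B)$ is binate. Let $L_0\le G(B)$ be finitely generated. Identify $B$ with $\mathbf R^n$ so that $0\notin Q$ and $L_0$ is supported in a closed round disc $E_0$ missing $0$. Choose closed round discs $E_0,E_1,\dots$, each in the interior of the next, all contained in a closed round disc $E$ missing $0$. For $\lambda$ large, the discs $K_m=\lambda^{-m}E_m$ are pairwise disjoint and converge to $0$.

Take $t_0\in\mathscr H(B)$ equal to $x\mapsto x/\lambda$ on a round disc centred at $0$ and containing $E$. Thus $t_0(K_m)$ lies in the interior of $K_{m+1}$. Choose an open round disc centred at $0$ that contains the support of $t_0$ and whose boundary misses $Q$. Let $U$ be this disc with $0$ removed.

The $K_m$ form a locally finite family in $U$. Proposition 3.3, with $\epsilon$ small enough, therefore gives $t\in G(B)$ such that $t(K_m)\subseteq K_{m+1}$ for all $m$. For $g\in L_0$, put
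$$\psi(g)=\prod_{m\ge1}t^mgt^{-m}.$$
The factors have disjoint supports converging to $0\notin Q$, so $\psi(g)$ is a homeomorphism and belongs to $G(B)$. The map $\psi$ is a homomorphism, and $t^{-1}\psi(g)t=g\psi(g)$. ∎

## 4. Assembling homeomorphisms

Throughout this section, $G\le\mathscr H$ is flexible.

### 4.1. First properties

**Lemma 4.1.**

1. *$G$ is dense and contains every homeomorphism that is admissible on $M$.*
2. *If $B$ is a finite disjoint union of balls $B_i$, then $G(B)=\prod_iG(B_i)$, and this group has commuting conjugates.*
3. *Let $A\subseteq V\subseteq M$ with $A$ compact and $V$ open. To every admissible embedding $f\colon V\to M$ with $\|f\|$ small enough, one can assign $\kappa(f)\in G$ equal to $f$ on $A$. This can be done so that $\kappa$ sends the inclusion to $1$, and $\|\kappa(f)\|\to0$ as $\|f\|\to0$.*

*Proof.* For (1), take $C=\varnothing$ and $C=M$ in the definition of flexibility.

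The product decomposition in (2) follows from (1), so we may assume $B=\mathbf R^n$. A finitely generated subgroup is supported in a compact set $K$ in the interior of a closed round disc $E$. Choose a closed round disc $E'\subseteq E\setminus K$ and $t_0\in\mathscr H(B)$ sending $E$ into the interior of $E'$. Approximate $t_0$ by $t\in G$, keeping it trivial outside a large disc. Then $t(E)\subseteq E'$, so $t^m(K)\subseteq E'$ is disjoint from $K$ for all $m\geq1$.

For (3), apply (M2) to a compact neighborhood of $A$ in $V$. The resulting homeomorphism is admissible on $A$, so flexibility yields a small element of $G$ equal to $f$ on $A$. If $f$ is not the inclusion, choose as $\kappa(f)$ such an element whose norm exceeds the infimum by at most $\|f\|$. ∎

No continuity of $\kappa$ is claimed. It matters only that $\kappa(f)$ is a function of $f\colon V\to M$.

### 4.2. Colorings

**Lemma 4.2.** *For every $D\geq 1$ there is an integer $\nu(D)$ with the following property. For every $s>0$, any $s$-separated subset of $M$ can be colored with $\nu(D)$ colors so that distinct points of the same color are at distance at least $Ds$.*

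*Proof.* A compact Riemannian manifold is a doubling metric space. Hence a metric ball of radius $Ds$ contains a number of $s$-separated points that is bounded independently of $s$. Color greedily. ∎

### 4.3. Interpolation

**Definition 4.3.** Let $L$ be a group and $1\in T\subseteq L$. An **interpolation** of type $(N,q)$ on $T$ consists of a map $\Phi$ from the set of $T$-small $N$-tuples to $L$, and of subgroups $L_I\le L$ indexed by the sets $I\subseteq\{1,\dots,N\}$ with $|I|\le q$, such that:

- **(a)** $\Phi(\gamma g_1,\dots,\gamma g_N)=\gamma\,\Phi(g_1,\dots,g_N)$ for $\gamma\in L$, and $\Phi(g,\dots,g)=g$;
- **(b)** $L_J\le L_I$ whenever $J\subseteq I$;
- **(c)** $\Phi(\mathbf g)^{-1}\Phi(\mathbf g')\in L_I$ whenever $\mathbf g$ and $\mathbf g'$ agree at all indices outside $I$.

**Theorem 4.4.** *For every $q\ge1$ there is $N$ with the following property. For every $\varepsilon>0$ there are $\delta>0$ and an interpolation of type $(N,q)$ on $\{g\in G:\|g\|<\delta\}$ such that:*

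- *$\|g_1^{-1}\Phi(g_1,\dots,g_N)\|<\varepsilon$ for all $\delta$-small tuples;*
- *each $L_I$ equals $G(B_I)$, where $B_I$ is a finite disjoint union of balls of diameter less than $\varepsilon$.*

The independence of $N$ from $\varepsilon$ will be essential for bounded cohomology.

*Proof.* Put
$$a=\nu(4),\qquad D=5a\cdot3^{q^2+2q},\qquad N=\nu(D).$$
Choose $s>0$ such that $Ds$ is smaller than both $\varepsilon/2$ and the injectivity radius. Let $X$ be a maximal $s$-separated set, so that the open metric balls $B(x,s)$ with $x\in X$ cover $M$.

**First step: one variable for each point of $X$.** Write $X=X_1\sqcup\dots\sqcup X_a$, where distinct points of each $X_j$ are at distance at least $4s$. Let $W_j(\rho)$ be the open $\rho$-neighborhood of $X_1\cup\dots\cup X_j$, with $W_0(\rho)=\varnothing$. Fix radii
$$2s=\rho_0>\rho_1'>\rho_1>\dots>\rho_a'>\rho_a=s.$$

Given a $\delta$-small family $(g_x)_{x\in X}$ in $G$, we construct admissible embeddings $F_j\colon W_j(\rho_j)\to M$, starting from the empty map $F_0$. Let $g$ be any member of the family. As part of the induction, $\|g^{-1}F_j\|$ will tend to zero with $\delta$, uniformly over all families.

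For $x\in X_j$, consider the open set and the compact subset
$$V_x=W_{j-1}(\rho_{j-1})\cap B(x,\rho_{j-1}),\qquad A_x=\overline{W_{j-1}(\rho_j')}\cap\overline{B(x,\rho_j')}.$$
Let $\kappa_x$ be given by Lemma 4.1(3) for this pair, chosen independently of the family. For $\delta$ small, it applies to $f_x=g_x^{-1}F_{j-1}|_{V_x}$. Define $F_j'$ on $W_j(\rho_j')$ by
$$F_j'=F_{j-1}\ \text{ on } W_{j-1}(\rho_j'),\qquad F'_j=g_x\,\kappa_x(f_x)\ \text{ on } B(x,\rho_j')\ \text{ for } x\in X_j.$$
The metric balls involved are pairwise disjoint, and the two formulas agree on $A_x$. Thus $F_j'$ is a well-defined admissible local homeomorphism, and $\|g^{-1}F_j'\|\to0$ as $\delta\to0$. Let $F_j$ be its restriction to $W_j(\rho_j)$.

Two points with the same image under $F_j$ are at distance at most $2\|g^{-1}F_j'\|$, which we may assume is less than $\rho_j'-\rho_j$. They then lie together in $W_{j-1}(\rho_j')$ or in one of the $B(x,\rho_j')$. Since $F_j'$ is injective on each of these sets, $F_j$ is an embedding.

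The last map $F_a$ is an embedding of the closed connected manifold $M$ into itself, hence a homeomorphism. It belongs to $G$ by Lemma 4.1(1). Denote it by $\Phi_0((g_x)_{x\in X})$.

Translating the family on the left does not change the maps $f_x$, so $\Phi_0$ is equivariant. For a constant family with value $g$, every $f_x$ is an inclusion and $\Phi_0=g$. Finally, the values of $F_j$ on $B(x,\rho_j)$ depend only on $g_x$ and on the restriction of $F_{j-1}$ to $B(x,2s)$, while elsewhere $F_j=F_{j-1}$. By induction,

$$\text{the value of }\Phi_0\text{ at } y \text{ depends only on the } g_x \text{ with } d(x,y)<4as.\tag{$*$}$$

**Second step: grouping the variables.** Choose a coloring $c\colon X\to\{1,\dots,N\}$ in which distinct points of the same color are at distance at least $Ds$. Put
$$\Phi(g_1,\dots,g_N)=\Phi_0\big((g_{c(x)})_{x\in X}\big).$$
Condition (a) holds, and so does the required estimate once $\delta$ is small enough.

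Let $r_k=5a\cdot 3^{qk}s$, and put $B_\varnothing=\varnothing$. For $|I|=k\in\{1,\dots,q\}$, start with the open metric balls of radius $r_k$ centred at the points of $c^{-1}(I)$. Whenever two balls of the current collection meet, replace both by the larger one with its radius tripled. The new ball contains the two old ones. A ball formed from $m$ initial ones has radius at most $3^{m-1}r_k$.

We claim that $m\le q$ throughout. Otherwise, the first ball with $m>q$ has $m\le2q$. It contains two points of the same color, at distance less than $2\cdot3^{2q-1}r_k<Ds$. This contradicts the choice of $c$.

The process thus ends with disjoint metric balls of radius at most $3^{q-1}r_k<Ds$. They are homeomorphic to $\mathbf R^n$ and have diameter less than $\varepsilon$. Their union $B_I$ contains the open $r_k$-neighborhood of $c^{-1}(I)$ and is contained in its open $r_{k+1}$-neighborhood. Hence $B_J\subseteq B_I$ for $J\subseteq I$, which gives (b).

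If $\mathbf g$ and $\mathbf g'$ agree outside $I$, then by $(*)$ the element $\Phi(\mathbf g)^{-1}\Phi(\mathbf g')$ is supported in the closed $4as$-neighborhood of $c^{-1}(I)$. This is a compact subset of $B_I$, which gives (c). ∎

## 5. Small simplices

The following statement is purely algebraic.

**Proposition 5.1.** *Let $L$ be a group with an interpolation of type $(N,q)$ on $T$, where $q\geq1$.*

1. *Suppose that all $L_I$ are acyclic. Then every cycle in $\bar C^T_q(L)$ bounds a combination of simplices of two kinds: simplices of some $L_I$, and simplices $(\Phi(\mathbf g^0),\dots,\Phi(\mathbf g^{q+1}))$ for which the entries of all the $\mathbf g^i$ together are $T$-small.*
2. *Suppose that all $L_I$ have commuting conjugates. Then every bounded $q$-cocycle $\omega$ on $L$ agrees on $T$-small simplices with the coboundary of a cochain of norm at most $\Lambda\|\omega\|_\infty$, where $\Lambda$ depends only on $N$ and $q$.*

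*Proof.* Let $P_*\subseteq C_*(L^N)$ be spanned by the simplices $(\mathbf g^0,\dots,\mathbf g^k)$ whose entries together are $T$-small. Let $R_*\subseteq C_*(L)^{\otimes N}$ be spanned by the tensors $\sigma_1\otimes\dots\otimes\sigma_N$ of simplices whose vertices together are $T$-small. The diagonal action of $L$ permutes both bases freely.

The Eilenberg–Zilber theorem provides the Alexander–Whitney map $\mathrm{AW}$, the shuffle map $\mathrm{EZ}$ and a natural homotopy between $\mathrm{EZ}\circ\mathrm{AW}$ and the identity. By naturality, all three are given by universal formulas in the vertices of the given simplices. They therefore restrict to equivariant maps $P\to R$, $R\to P$ and $P_*\to P_{*+1}$, whose $\ell^1$-norms are bounded in terms of $N$ and the degree.

Let $\Delta\colon C^T_*(L)\to P_*$ be induced by the diagonal. By (a), $\Phi$ induces an equivariant chain map $\Phi_*\colon P_*\to C_*(L)$, and $\Phi_*\Delta$ is the inclusion. Pass to coinvariants and put $\Psi=\Phi_*\circ\mathrm{EZ}\colon\bar R_*\to\bar C_*(L)$. For every $T$-small simplex $\sigma$, we obtain
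$$\sigma=\Psi(\mathrm{AW}\,\Delta\sigma)+\partial E\sigma+E\partial\sigma.\tag{5.1}$$
Here $E$ takes values in combinations of $\Phi$-images of simplices of $P$, and its norm is bounded in terms of $N$ and the degree.

Consider a basis tensor $\xi=\sigma_1\otimes\dots\otimes\sigma_N$ of degree $k\le q$, and put $I(\xi)=\{i:\dim\sigma_i>0\}$. This set has at most $k$ elements. The vertices occurring in $\mathrm{EZ}(\xi)$ are $N$-tuples whose $i$th entry is a vertex of $\sigma_i$. Any two of them agree outside $I(\xi)$, so (c) gives
$$\Psi(\xi)\in\bar C_k(L_{I(\xi)}).$$
Moreover, every term $\xi'$ of $\partial\xi$ satisfies $I(\xi')\subseteq I(\xi)$.

Assume that all $L_I$ are acyclic. We define $K=0$ in degree zero and construct $K(\xi)\in\bar C_{k+1}(L_{I(\xi)})$, for $1\le k\le q$, such that
$$\partial K(\xi)=\Psi(\xi)-K(\partial\xi).\tag{5.2}$$
By (b), the right-hand side lies in $\bar C_k(L_{I(\xi)})$. It is a cycle: for $k=1$ all chains of the bar complex are cycles, and for $k>1$ this follows from (5.2) in the preceding degree. Hence $K(\xi)$ exists.

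Put $Z=E+K\circ\mathrm{AW}\circ\Delta$. Equations (5.1) and (5.2) give
$$\sigma=\partial Z\sigma+Z\partial\sigma\qquad\text{for all $T$-small $q$-simplices }\sigma.\tag{5.3}$$
This proves (1).

For (2), solve (5.2) in the real $\ell^1$-chains of $L_{I(\xi)}$, using Lemma 2.1. By induction on $k$, the norm of $K(\xi)$ is bounded in terms of $N$ and $k$ only. The same then holds for $Z$. The cocycle $\omega$ extends continuously to $\ell^1$-chains and vanishes on their boundaries. By (5.3), the cochain $\omega\circ Z$, extended by zero to the other $(q-1)$-simplices, is as required. ∎

## 6. Acyclicity

**Lemma 6.1.** *Let $G$ be flexible, with $G(B)$ acyclic for all balls $B$. For all $q\ge1$ and $\varepsilon>0$ there is $0<\delta\le\varepsilon$ such that every cycle of $\bar C^\delta_q(G)$ bounds in $\bar C^\varepsilon_*(G)$.*

*Proof.* Apply Theorem 4.4 with $\varepsilon/3$, and arrange that $\delta\le\varepsilon/3$. The groups $G(B_I)$ are acyclic by Lemma 4.1(2) and the Künneth formula. Their elements have norm less than $\varepsilon/3$. Both kinds of simplices in Proposition 5.1(1) are therefore $\varepsilon$-small. ∎

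*Proof of Theorem 1.7(1).* The homotopy fibre of $BG\to B\mathscr H^\tau$ is $EG\times_G\mathscr H^\tau$. It is connected, because $G$ is dense and $\mathscr H^\tau$ is locally path-connected. Since $G$ permutes the singular simplices of $\mathscr H^\tau$ freely, the homology of the fibre is computed by the coinvariants $\mathrm{Sing}_*(\mathscr H^\tau)_G$. Fix $q\ge1$; we show that this complex is exact in degree $q$.

By (M1), there are radii $0<\varepsilon_0<\dots<\varepsilon_{q+1}$ such that the $2\varepsilon_{k-1}$-neighborhood of the identity contracts within its $\varepsilon_k$-neighborhood. By left invariance, the same holds around every point. Let $\delta\le\varepsilon_0$ be given by Lemma 6.1 for $\varepsilon_0$.

We first define an equivariant chain map
$$\beta\colon C_k^{\varepsilon_0}(G)\to\mathrm{Sing}_k(\mathscr H^\tau),\qquad k\le q+1,$$
such that $\beta(\sigma)$ lies within $\varepsilon_k$ of the first vertex of $\sigma$. On vertices, $\beta$ is the inclusion. For an orbit representative $\sigma$ of dimension $k\geq1$, the reduced cycle $\beta(\partial\sigma)$ lies within $2\varepsilon_{k-1}$ of the first vertex. It can therefore be filled within $\varepsilon_k$. We extend this choice equivariantly.

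In the other direction, density provides a $G$-equivariant map $\pi\colon\mathscr H\to G$ moving each point by less than $\delta/3$. Call a singular simplex *fine* if its diameter is less than $\delta/3$. Applying $\pi$ to vertices defines an equivariant chain map $\alpha$ from fine singular chains to $C^\delta_*(G)$.

For fine simplices $\sigma$ of dimension $k\le q$, we construct equivariantly a chain $Y(\sigma)$ within $\varepsilon_{k+1}$ of the first vertex of $\sigma$ such that
$$\partial Y(\sigma)=\sigma-\beta\alpha(\sigma)-Y(\partial\sigma).$$
This is possible by induction, since the right-hand side is a reduced cycle lying within $2\varepsilon_k$ of that vertex.

Now let $z$ be a $q$-cycle of $\mathrm{Sing}_*(\mathscr H^\tau)_G$. Barycentric subdivision is equivariant and equivariantly homotopic to the identity, so we may assume that $z$ consists of fine simplices. By the choice of $\delta$, we have $\alpha z=\partial w$ for some $w\in\bar C^{\varepsilon_0}_{q+1}(G)$. Then $z=\partial(Yz+\beta w)$, as required.

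Finally, let $\mathscr H'\le\mathscr H$ be open and put $G'=G\cap\mathscr H'$. By density, $G$ is transitive on $\mathscr H/\mathscr H'$. Hence $EG\times_G\mathscr H^\tau\simeq EG'\times_{G'}\mathscr H'^{\,\tau}$, and the homotopy fibre is unchanged. ∎

Together with Propositions 3.2 and 3.4, this proves Theorem 1.2 and the corresponding part of Theorem 1.6.

*Proof of Theorem 1.1.* By Kneser's theorem [Kn], the inclusions $\mathrm O(3)\to\mathrm{Homeo}(\mathbf S^2)^\tau$ and $\mathrm{SO}(3)\to\mathrm{Homeo}^+(\mathbf S^2)^\tau$ are homotopy equivalences. Apply Theorem 1.7(1) to these two groups. The remaining assertions are the classical computation of the cohomology of $B\mathrm{SO}(3)$. ∎

*Proof of Corollary 1.3.* Surjectivity follows from density. The identity component of $\mathscr H^\tau$ is open, and it is weakly contractible by Hamstrom's theorem [Ha]. Theorem 1.7(1) shows that its intersection with $\mathrm{Homeo}(S_M)$ is acyclic. The last assertion follows from the Lyndon–Hochschild–Serre spectral sequence. ∎

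## 7. Bounded cohomology

For a flexible group $G$, let $\mathscr N_G$ be the group of sequences $(g_j)$ in $G$ with $\|g_j\|\to0$, modulo the sequences that are eventually trivial.

**Theorem 7.1.** *The group $\mathscr N_G$ is boundedly acyclic.*

*Proof.* Let $\omega$ be a bounded cocycle of degree $q\ge1$. Let $N$ and $\delta(\varepsilon)$ be as in Theorem 4.4.

Consider a finite set $T\subseteq\mathscr N_G$ containing $1$, and choose representatives $(t_j)$ of its elements. Since these finitely many sequences tend to the identity, there is a sequence $\varepsilon_j\to0$ such that $\|t_j\|<\delta(\varepsilon_j)$ for all $t\in T$ and all large $j$. Let $\Phi_j$ and $B_{I,j}$ be the data given by Theorem 4.4 for $\varepsilon_j$.

If $\mathbf g$ is a $T$-small $N$-tuple in $\mathscr N_G$, then its $j$th term $\mathbf g_j$ is $\delta(\varepsilon_j)$-small for all large $j$. The sequence $\Phi_j(\mathbf g_j)$ is thus eventually defined. It tends to the identity, because it stays within $\varepsilon_j$ of the first entry of $\mathbf g_j$. Let $\Phi(\mathbf g)\in\mathscr N_G$ be its class.

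Let $L_I$ be the image in $\mathscr N_G$ of $\prod_jG(B_{I,j})$. This makes sense because the elements of $G(B_{I,j})$ have norm less than $\varepsilon_j$. Conditions (a)–(c) hold termwise, so we have an interpolation of type $(N,q)$ on $T$. By Lemma 4.1(2), each $L_I$ has commuting conjugates.

Proposition 5.1(2) gives a cochain $b_T$ whose coboundary equals $\omega$ on $T$-small simplices, with $\|b_T\|_\infty\le\Lambda\|\omega\|_\infty$. The constant $\Lambda$ does not depend on $T$. Every simplex is $T$-small once $T$ is large enough. Hence any pointwise accumulation point of the net $(b_T)$ is a bounded primitive of $\omega$. ∎

*Proof of Theorem 1.7(2).* Let $\mathscr H'\le\mathscr H$ be open and put $G'=G\cap\mathscr H'$. Denote the restriction by $\mathrm{res}\colon\mathrm H_b^*(\mathscr H')\to\mathrm H_b^*(G')$.

Let $\widetilde G$ be the group of sequences in $G'$ that converge in $\mathscr H'$, modulo the eventually trivial ones. The limit map $\ell_G\colon\widetilde G\to\mathscr H'$ is surjective by density. Its kernel is $\mathscr N_G$, since $\mathscr H'$ is open. By Theorem 7.1,
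$$\ell_G^*\colon\mathrm H_b^*(\mathscr H')\to\mathrm H^*_b(\widetilde G)$$
is an isomorphism.

Fix a non-principal ultrafilter on the natural numbers. Evaluating a bounded cochain of $G'$ term by term and taking the ultralimit gives a bounded cochain of $\widetilde G$. This defines a map $u_G\colon\mathrm H_b^*(G')\to\mathrm H_b^*(\widetilde G)$. Put $e_G=(\ell_G^*)^{-1}u_G$.

Let $\iota\colon G'\to\widetilde G$ be given by constant sequences. Then $\iota^*u_G=\mathrm{id}$ and $\iota^*\ell_G^*=\mathrm{res}$. Consequently,
$$\mathrm{res}\circ e_G=\mathrm{id}.$$

The group $\mathscr H$ is itself flexible, and in that case $\mathrm{res}$ is the identity. Thus $u_{\mathscr H}=\ell_{\mathscr H}^*$. Restricting this equality along $\widetilde G\to\widetilde{\mathscr H}$ gives $u_G\circ\mathrm{res}=\ell_G^*$. In other words, $e_G\circ\mathrm{res}=\mathrm{id}$. ∎

With Propositions 3.2 and 3.4, this proves Theorem 1.4 and completes the proof of Theorem 1.6.

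*Proof of Corollary 1.5.* The group $\mathrm{Homeo}^+(\mathbf S^2)$ has vanishing $\mathrm H^2_b$ and $\mathrm H^3_b$ by [MN], and no positive power of its class $p_1$ is bounded by [FMN]. Restriction to $\mathrm{Homeo}^+(S)$ is an isomorphism in bounded cohomology by Theorem 1.7(2). It is also an isomorphism in ordinary cohomology, by Theorem 1.7(1) and Thurston's theorem. The first assertions follow by naturality of the comparison map.

For an orientable surface of genus at least two, the identity component of $\mathscr H$ has infinite-dimensional $\mathrm H^2_b$ by [BHW]. Apply Theorem 1.7(2) to this open subgroup. ∎
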